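\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{numlemma}{Numerical Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\title[The honeycomb and the first Neumann eigenvalue]{The Honeycomb Maximizes the First Positive Neumann Eigenvalue among All Partitions of the Plane}
\author{Claude}
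\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P15; Secondary 49Q10, 52C20}
\keywords{Neumann eigenvalue, honeycomb, optimal partition, plane tile, Delaunay triangulation}
\begin{document}
\begin{abstract}
Among planar partitions with a given mean cell area, the regular honeycomb maximizes the smallest first positive Neumann eigenvalue of the cells. No convexity, regularity or equal-area condition is imposed on the cells. In particular, the regular hexagon has the largest first positive Neumann eigenvalue of all plane tiles of the same area.
\end{abstract}
\maketitle

\section{Introduction}
We establish the honeycomb theorem for the first positive Neumann eigenvalue by transplanting the hexagonal eigenfunctions to Delaunay triangulations and centering all cells at once.

A \emph{cell} is a bounded measurable set $\Omega\subset\R^2$ of positive area. Put
\begin{equation}\label{eq:mu}
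 \mu_1(\Omega)=\inf\left\{\frac{\int_\Omega|\nabla u|^2}{\int_\Omega u^2}:
 u\in H^1(\R^2),\ \int_\Omega u=0,\ \int_\Omega u^2>0\right\}.
\end{equation}
For a connected Lipschitz domain this is the first positive Neumann eigenvalue. For any open set it is at least the Neumann spectral gap. Partitions are understood up to null sets. Let $H$ be the regular hexagon of inradius one, and set
\[
 |H|=2\sqrt3,\qquad \mu=\mu_1(H).
\]

The Szeg\H{o}--Weinberger inequality \cite{Szego,Weinberger} bounds $|\Omega|\mu_1(\Omega)$ by its value $10.649\ldots$ on a disk. We find the sharp constant for cells that fill the plane.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset\R^2$ be a lattice, and let $\Omega_1,\ldots,\Omega_N$ be cells whose $\Lambda$-translates partition $\R^2$. Then
\begin{equation}\label{eq:main}
 \frac{\covol\Lambda}{N}\,\min_{1\le i\le N}\mu_1(\Omega_i)\le |H|\,\mu_1(H).
\end{equation}
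The regular honeycomb gives equality.
\end{theorem}

Periodicity can be replaced by a boundary term. Fix a tiling by translates of $H$. Let $N_\partial(\Omega)$ count the hexagons that meet both $\Omega$ and its complement in positive area.

\begin{theorem}\label{thm:region}
There is an absolute constant $C$ such that, whenever $\Omega$ is partitioned into $N$ cells with $\mu_1(\Omega_i)\ge\mu_1(H)$,
\[
 |\Omega|\le N|H|+CN_\partial(\Omega).
\]
\end{theorem}

\begin{corollary}\label{cor}
\textup{(i)} If congruent copies of a cell $\Omega$ tile the plane, then $|\Omega|\mu_1(\Omega)\le|H|\mu_1(H)$.

\textup{(ii)} For a bounded convex or polygonal domain $\Omega$,
\[
 \sup_{\Omega=\Omega_1\sqcup\cdots\sqcup\Omega_N}\ \min_i\mu_1(\Omega_i)
 =\frac{|H|\mu_1(H)}{|\Omega|}\,N+O(\sqrt N).
\]
\end{corollary}

We do not classify the cases of equality. The certified value of the constant is $|H|\mu_1(H)=10.504\ldots$ \cite{LuoXie}. Our proof does not use this enclosure, and it needs no machine computation.

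\begin{remark}[Weights]
We prove \eqref{eq:main} for partitions of unity as well. Applied to the normalized fiber lengths in \cite[Section~2]{DengLuo}, it gives $\mu_1(V_\Lambda)\le|H|\mu_1(H)\,|v|$ for the Voronoi cell of any lattice $\Lambda\subset\R^3$ of covolume one and any primitive $v\in\Lambda$. Thin hexagonal prisms attain this bound.
\end{remark}

Deng and Luo \cite{DengLuo} showed that the body-centered cubic lattice maximizes $\mu_1$ among three-dimensional lattice Voronoi cells of fixed volume. Their planar estimate, which uses radial trials, gives \eqref{eq:main} for $N=1$ with the constant $10.634$. Following the case of triangles \cite{LS}, Luo and Xie \cite{LuoXie} proved that the regular $n$-gon maximizes $|\Omega|\mu_1(\Omega)$ among simple $n$-gons. This covers Corollary~\ref{cor}(i) for polygons with at most six sides, and hence for convex tiles. P\'olya's bound for tiles \cite{Polya} has the constant $4\pi$.

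For perimeter, Hales \cite{Hales} proved the honeycomb theorem with arbitrary cells; for the convex case see \cite{FT}. Bucur and Fragal\`a \cite{BF} removed convexity for the Cheeger constant. For the first Dirichlet eigenvalue the statement is the conjecture of Caffarelli and Lin \cite{CL}. It has been studied for convex cells in \cite{BFVV,CFN} and was recently proved for them by Li \cite{Li}. We know of no earlier sharp honeycomb theorem with unrestricted cells for a Dirichlet or Neumann eigenvalue.

Section~\ref{sec:geometry} describes the Delaunay geometry, and Section~\ref{sec:spectrum} estimates the first eigenfunctions of $H$. Sections~\ref{sec:local} and \ref{sec:global} bound the energy of a trial field attached to an arbitrary periodic point set. The cells enter only in Section~\ref{sec:centering}, where a fixed point selects the point set. The Appendix proves the two numerical lemmas.

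\section{Delaunay reduction and geometric bounds}\label{sec:geometry}
Signed Delaunay angles cut the plane into triangular pieces. They also define a metric on the Voronoi graph, which lets each trial function extend beyond its own Voronoi cell.

Fix a nonempty discrete $\Lambda$-periodic set of \emph{sites}, and let $d(x)$ be the distance to it. Choose a $\Lambda$-periodic Delaunay triangulation. Modulo $\Lambda$, it has twice as many triangles as sites. For a side $e$ of a triangle $T$, let $2h_e$ be its length and put
\[
 \theta(T,e)=\frac\pi2-(\text{the angle of $T$ opposite to }e).
\]
Write $\theta'(T,e)=\theta(T',e)$, where $T'$ is the other triangle on $e$. Let $T_e$ be the isosceles triangle with base $e$ and vertex at the circumcenter of $T$. Then
\begin{equation}\label{eq:signed}
 \sum_e\theta(T,e)=\frac\pi2,\qquad \theta(T,e)+\theta'(T,e)\ge0,\qquad
 \1_T=\sum_e\sgn\theta(T,e)\,\1_{T_e}\quad\text{a.e.}
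\end{equation}

\begin{lemma}[Extension of the angle]\label{lem:phase}
For each site $b$ there is a real function $\chi_b$, locally Lipschitz off the sites and bounded on bounded sets, with the following property. In every Voronoi cell, in polar coordinates about the site of that cell,
\[
 \psi_b(x)=\arg(x-b)+\chi_b(x)
\]
is a $1$-Lipschitz function of the polar angle alone. In particular, $d\,e^{\mathrm i\psi_b}$ is $1$-Lipschitz on $\R^2$.
\end{lemma}
\begin{proof}
Measure an arc of a Voronoi edge by the angle it subtends at either adjacent site. The edge dual to $e$ then has length $\theta+\theta'$. Two of the numbers $\theta(T,e)$ add up to the angle between the two sides. This is also the angle through which a path in the dual graph turns when it crosses these sides. A simple closed polygon turns through at least $2\pi$ in total, so every cycle has length at least $2\pi$. (This is Rivin's condition \cite{Rivin}.) Splitting a closed walk into cycles shows that its length is at least $2\pi$ times the modulus of its winding number about $b$.

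Lift the graph to the universal cover of $\R^2\setminus\{b\}$, and let $\Gamma_b$ be the lifted boundary of the cell of $b$. On $\Gamma_b$, the function $\arg(x-b)$ is an arclength parameter. A path between two points of $\Gamma_b$ whose arguments differ by $2\pi j-t$, with $0\le t<2\pi$, closes up with an arc of length $t$. Its length is therefore at least $2\pi j-t$. Hence McShane's formula
\[
 \psi_b(x)=\inf_{y\in\Gamma_b}\bigl(\arg(y-b)+\dist_{\rm graph}(x,y)\bigr)
\]
gives a $1$-Lipschitz extension from $\Gamma_b$, and $\psi_b-\arg(x-b)$ is single-valued. Extend $\psi_b$ into each Voronoi cell so that it is constant on the rays from the site.
\end{proof}

Fix
\[
 h_*=0.525,\qquad \beta=25^\circ .
\]
Call a Delaunay triangle \emph{small} if it is obtuse and all its sides have $h_e\le h_*$. Let $Z$ be the union of the closed small triangles.

For an edge $e$, add $\sgn\theta(T,e)\1_{T_e}$ over the triangles $T$ on $e$ that are not small. The sum is an indicator function. Indeed, a negative term forces $h_e>h_*$, so $T'$ is not small, and $T_e\subset T'_e$. The edge and its bisector cut the resulting set into mirror pairs of \emph{pieces}
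\begin{equation}\label{eq:piece}
 \Pi=\{b+ug_1+vg_2:0\le v\le u\le1\},\qquad g_1=h(1,t),\quad g_2=h(0,L),\quad h=h_e .
\end{equation}
Here the \emph{apex} $b$ is an endpoint of $e$, and the coordinates are orthonormal with first axis along $e$. The \emph{base} $u=1$ lies on the bisector. There are two kinds of piece.
\begin{itemize}
\item A \emph{right piece} is half of some $T_e$, with $t=0$ and $L=\tan\theta(T,e)$. It is \emph{exposed} if $\theta'(T,e)<0$; then $T'$ is small.
\item A \emph{skew piece} has $h>h_*$, $t=\tan\theta_1$ and $t+L=\tan\theta_2$, where $-\theta_1<0<\theta_2$ are the two angles of $e$.
\end{itemize}
By \eqref{eq:signed}, the pieces tile $\R^2\setminus Z$. Adjacent pieces either share a whole side through a common apex or are mirror images across their base.

If no triangle is declared small, the same construction gives the \emph{Voronoi pieces}. These tile the plane, and each lies in the Voronoi cell of its apex. Every piece that is not exposed is a Voronoi piece.

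On a right piece, $b+ug_1+vg_2$ lies within distance $(1-v)|g_1+g_2|$ of the circumcenter $b+g_1+g_2$. The open circumdisk contains no site, so
\begin{equation}\label{eq:exposed}
 d(b+ug_1+vg_2)\ge v\,|g_1+g_2|.
\end{equation}
For $x\notin Z$, let $r(x)$ be the distance to the apex of its piece. Then $r=d$ off the exposed pieces, and $d\le r\le d+h_*$ on them.

A \emph{cap} is an isosceles triangle with base angles $\beta$, erected outward on a side of a small triangle.

\begin{lemma}\label{lem:caps}
Let $B=\{x\notin Z:\dist(x,Z)<r(x)\sin\beta\}$.

\textup{(i)} Almost every $x\in B$ lies in a cap and has $r(x)\le|x-b|$, where $b$ is the nearer endpoint of the base of that cap.

\textup{(ii)} If $T$ is acute, with $h_e\ge0.58$ and $\theta'(T,e)\ge0$ on all sides, then $T\cap B=\varnothing$.
\end{lemma}
\begin{proof}
(i) Let $z\in Z$ be nearest to $x$. Along $[z,x]$ the apex changes only across bisectors, and each time to the nearer site. So $r(y)^2-|y|^2$ is concave on this segment, and $r(x)\le|x-b|$ for the apex $b$ of the first piece. If $z$ were a site, then $b=z$ and $x\notin B$. Thus $z$ is interior to a side of a small triangle, $x-z$ is normal to that side, and $b$ is its nearer endpoint. Now $|x-z|<|x-b|\sin\beta$ places $x$ in the cap.

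(ii) On $T$ we have $r=d$, and the open disk with diameter a side $e$ of $T$ contains no site. A side $e'$ of a small triangle can therefore meet this disk only in a whole chord, which does not cross $e$. The distance to the line of that chord is affine on $e$ and nonnegative at the endpoints. At the midpoint it is at least $(h_e^2-h_*^2)^{1/2}\ge h_e\sin\beta$. Points outside the disk are at distance at least $d(x)$ from $x\in e$. Hence $\dist(x,e')\ge d(x)\sin\beta$ on $\partial T$. This extends to $T$, since a shortest segment to $e'$ meets $\partial T$ and $d$ is $1$-Lipschitz.
\end{proof}

\section{The spectrum of the hexagonal cell}\label{sec:spectrum}
The first eigenfunctions of $H$ form an equivariant vector field. A comparison with a sine field controls the few moments that we need.

Center $H$ at $0$ with two sides on $x_1=\pm1$, and put $(u,v)=(x_1,\sqrt3x_2)$. The triangle $\Delta=\{0<v<u<1\}$ is a fundamental domain for the symmetry group $D_6$. Write $\av{\cdot}$ for the average over $\Delta$. A $D_6$-equivariant field is determined by its restriction
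\[
 U=(p,q/\sqrt3),\qquad q(u,0)=0,\qquad p(u,u)=q(u,u),
\]
and its Rayleigh quotient is
\begin{equation}\label{eq:quot}
 \frac{\av{p_u^2+3p_v^2+q_u^2/3+q_v^2}}{\av{p^2+q^2/3}}.
\end{equation}
Let $U^0$ be the field with $p=\sin(\pi u/2)$ and $q=\sin(\pi v/2)$. Its quotient and the share of its second component in the mass are
\[
 R_0=\frac{\pi^2/8}{1/3+2/(3\pi^2)}=3.07747\ldots,\qquad
 m_*=\frac{1/4-\pi^{-2}}{1+2\pi^{-2}}=0.12362\ldots .
\]

\begin{lemma}\label{lem:rep}
The first eigenvalue of \eqref{eq:quot} is $\mu\le R_0$, and the second is at least $4\pi^2/3$.
\end{lemma}
\begin{proof}
Equivariant fields have mean zero, so $\mu\le R_0$. The double of $\Delta$ is an equilateral triangle of side $2/\sqrt3$. By Lam\'e's formula its first positive Neumann eigenvalue is $4\pi^2/3$. Dropping the condition on $u=v$ gives the second assertion.

The same value excludes the trivial representation from the first eigenspace of $H$. Functions in the other three characters vanish on $v=0$ or on $u=v$, and vertical slices of $\Delta$ bound their quotient below by $3\pi^2/4$. The nonstandard two-dimensional representation contains a function odd in both coordinates, for which slices of $H$ give $\pi^2/4+3\pi^2/16$. Both numbers exceed $R_0$, so only the standard representation occurs.
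\end{proof}

\begin{numlemma}\label{num:mu}
$\mu\ge3.01$.
\end{numlemma}

From now on $U=(p,q/\sqrt3)$ is a first eigenfield. By the regularity theory for polygons \cite{Grisvard}, $U\in H^2(H)\cap C^1(\overline H)$ and $\int_H|D^2U_j|^2=\int_H(\Delta U_j)^2$. Define $a,m,d_1,d_2$ by
\begin{equation}\label{eq:moments}
 a=\mu\av{p^2+q^2/3},\qquad \mu\av{q^2}=3ma,\qquad 3\av{p_v^2}=d_1a,\qquad \av{q_u^2}=3d_2a .
\end{equation}

\begin{lemma}\label{lem:moments}
$m\ge0.097$ and $d_1+d_2\le0.0254$.
\end{lemma}
\begin{proof}
In this proof, normalize $U$ and $U^0$ in $L^2(\Delta)$. Put $\cos\vartheta=(U,U^0)\ge0$ and $\epsilon=R_0-\mu\le0.06748$. Lemma~\ref{lem:rep} gives
\begin{equation}\label{eq:angle}
 \sin^2\vartheta\le\frac{\epsilon}{4\pi^2/3-\mu}\le0.00665.
\end{equation}
Test the equation for $U$ with $U^0$ and integrate by parts. The two boundary terms on $u=v$ cancel, and
$\mu(U,U^0)=\frac{\pi^2}4(U_1,U^0_1)+\frac{3\pi^2}4(U_2,U^0_2)$. Hence
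\begin{equation}\label{eq:kappa}
 \varkappa:=\frac{(U_2,U^0_2)}{(U,U^0)}=\frac{2\mu}{\pi^2}-\frac12=m_*-\frac{2\epsilon}{\pi^2}\ge0.10995.
\end{equation}
By Cauchy--Schwarz, $m\ge\varkappa^2\cos^2\vartheta/m_*\ge0.097$.

The field $V=U-\cos\vartheta\,U^0$ has $\int|\nabla V|^2=\mu\sin^2\vartheta+\epsilon\cos^2\vartheta$. Its off-diagonal derivatives are those of $U$. Vertical slices and \eqref{eq:kappa} give
\[
 \int(\partial_2V_2)^2\ge\frac{3\pi^2}4\,\frac{(m_*-\varkappa)^2}{m_*}\cos^2\vartheta\ge2.458\,\epsilon^2\cos^2\vartheta .
\]
Therefore $d_1+d_2\le\sin^2\vartheta+(\epsilon-2.458\epsilon^2)/\mu\le0.0254$.
\end{proof}

Let $f(u)=p(u,0)$. Put
\[
\begin{gathered}
 \gamma=f(1),\qquad \omega(u)=f(u)-\gamma u,\qquad D=2\int_0^1f'^2,\qquad G=D-2\gamma^2,\\
 m_0=\int_0^1uf^2,\qquad m_1=\frac12\Bigl(\int_0^1f\Bigr)^2,\qquad m_2=\int_0^1(1-u)f^2,\qquad
 \nu=\frac{m_0-m_2}{m_0+m_2}.
\end{gathered}
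\]
Define $n_0,n_1,n_2$ like $m_0,m_1,m_2$, with $\omega$ in place of $f$.

\begin{numlemma}\label{num:profile}
The field $U$ can be normalized so that $f$ is increasing, $f'(0)>0$, and
\[
\begin{gathered}
 2.17\le a\le2.48,\quad 2.467\le D\le2.4743,\quad|\gamma-1|\le0.0176,\quad G\le0.545,\quad 0.39\le\nu\le0.42,\\
 0.347\le m_0\le0.356,\quad m_1\ge0.2,\quad0.145\le m_2\le0.153,\quad 0.5\le m_0+m_2\le0.5002,\\
 n_0\le0.0159,\quad n_1\le0.012,\quad n_2\le0.014,\quad|\omega(u)|\le0.68u .
\end{gathered}
\]
\end{numlemma}

We keep this normalization. It follows that
\begin{equation}\label{eq:K}
 M:=D+a\in[4.637,4.955],\qquad K:=\frac{M^2}{8\mu(m_0+m_2)}\ge1.74,\qquad \sqrt3\,a\ge2.097K .
\end{equation}

\section{Sharp comparison near the equilateral triangle}\label{sec:local}
We push $U$ forward, as a vector field, to the six right pieces of an acute triangle. Its energy then depends only on the moments \eqref{eq:moments}. Linear transplantation of eigenfunctions is classical; see \cite{LS}, and compare the sector method of \cite{LuoXie}.

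Define the \emph{cost} of a field $Y$ on a set $\Pi$ by
\[
 \E(Y;\Pi)=\int_\Pi\bigl(|\nabla Y|^2-\mu|Y|^2+a\bigr),
\]
with gradients taken piece by piece. In the honeycomb, $U$ costs $\sqrt3\,a$ per Delaunay triangle.

On a piece \eqref{eq:piece}, define the \emph{product field} and its displacement by
\begin{equation}\label{eq:product}
 P=f(u)g_1+f(v)g_2,\qquad \bar w=P-\gamma(x-b)=\omega(u)g_1+\omega(v)g_2 .
\end{equation}
The map $x+\bar w/\gamma$ sends the piece onto itself. The field $\bar w$ is tangent to the sides and continuous across adjacent pieces. Since $g_1\cdot g_2\ge0$, we have $|\bar w|\le0.68|x-b|$. From $|\nabla P|^2=f'(u)^2+f'(v)^2+t^2(f'(u)-f'(v))^2$ we obtain
\begin{equation}\label{eq:piececost}
 2\E(P;\Pi)=h^2L\Bigl[M+Gt^2-2\mu h^2\bigl(m_0(1+t^2)+2m_1tL+m_2L^2\bigr)\Bigr].
\end{equation}

Let $T$ be acute, with angles $A_j$ and circumradius $R$. On the six halves of the triangles $T_e$, put
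\[
 U_T=p(u,v)g_1+q(u,v)g_2 .
\]
Then $U_T=P$ on $\partial T$. Both fields are continuous across the circumradii and mirror symmetric across the bases. Set
\[
 \sigma=\frac8{3\sqrt3}\prod_j\sin A_j,\qquad \zeta=8\prod_j\cos A_j,\qquad\xi=1-\zeta .
\]
Thus $|T|=\frac{3\sqrt3}4\sigma R^2$, and $\xi\ge0$ vanishes exactly for the equilateral triangle.

\begin{proposition}\label{prop:local}
\textup{(i)} If $\xi\le0.36$, then $\E(U_T;T)\le\sqrt3\,a$.

\textup{(ii)} $\E(P;T)\le\sqrt3\,a$ if $R\ge1.9$, and also if $\xi\ge0.355$ and all $\cos A_j\ge0.17$.

\textup{(iii)} If $R\le2$, then $\lambda\mapsto\E(P+\lambda(U_T-P);T)$ is convex.
\end{proposition}
\begin{proof}
Let $A_1$ be the largest angle, $y=\cos A_1\le\frac12$ and $z=\cos(A_2-A_3)\le1$. Then
\[
 \sigma=\frac4{3\sqrt3}(z+y)\sin A_1,\qquad \zeta=4y(z-y).
\]
In particular $\xi\ge(1-2y)^2$, so $\xi\le0.36$ implies $y\ge0.2$. We claim
\begin{equation}\label{eq:shape}
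 y\ge0.17\quad\Longrightarrow\quad\sigma\le1-0.258\,\xi .
\end{equation}
The quantity $\sigma+0.258\xi$ increases with $z$, so we may take $z=1$. Then $\xi=(1-2y)^2$ and $\sigma^2=1-\xi(11+12y+4y^2)/27$. The claim becomes
\[
 \frac{11+12y+4y^2}{27}+0.258^2(1-2y)^2\ge0.516 .
\]
This holds at $y=0.17$, and the left side is increasing.

(i) The pieces on the side opposite to $A_j$ have legs $R\sin A_j$ and $R\cos A_j$. Their areas are proportional to $\sin2A_j$. With these weights, the averages of $\sin^2A_j$, $\tan^2A_j$ and $\cot^2A_j$ are
\begin{equation}\label{eq:averages}
 \frac12+\frac\zeta4,\qquad\frac4\zeta-1,\qquad\frac{4(8+\zeta)}{27\sigma^2}-1 .
\end{equation}
By \eqref{eq:moments}, the cost of $U_T$ per unit area of such a piece is
\[
 a\Bigl[2+d_1\bigl(\tfrac13\tan^2A_j-1\bigr)+d_2(3\cot^2A_j-1)-R^2\bigl((1-m)\sin^2A_j+3m\cos^2A_j\bigr)\Bigr].
\]
Consequently
\[
 \E(U_T;T)=a|T|\Bigl[2(1+\delta)-\tfrac34R^2\Bigl(1-\tfrac{1-4m}3\xi\Bigr)\Bigr],\qquad
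 \delta=\frac{2d_1\xi}{3(1-\xi)}+d_2\Bigl(\frac{2(9-\xi)}{9\sigma^2}-2\Bigr).
\]
Maximizing over $R$ and using $m\ge0.097$ gives
\[
 \E(U_T;T)\le\sqrt3\,a\,\frac{\sigma(1+\delta)^2}{1-0.204\,\xi}.
\]
Since $\prod\tan A_j\ge3\sqrt3$, we have $\sigma\ge\zeta\ge0.64$. In this range $\sigma(1+\delta)^2$ increases with $\sigma$, so by \eqref{eq:shape} we may put $\sigma=1-0.258\xi$. The coefficients of $d_1$ and $d_2$ are then convex in $\xi$ and vanish at $0$. At $\xi=0.36$ both are at most $0.375$. Hence $\delta\le0.0254\cdot1.042\,\xi$, and
\[
 \sigma(1+\delta)^2\le(1-0.258\xi)(1+0.054\xi)\le1-0.204\,\xi .
\]

(ii) By \eqref{eq:piececost} and \eqref{eq:averages},
\[
 \E(P;T)=|T|\bigl[M-\mu(m_0+m_2)R^2(1+\nu\zeta/2)\bigr]\le\frac{3\sqrt3}2\,\frac{K\sigma}{1+\nu\zeta/2}.
\]
The bracket is negative for $R\ge1.9$. In the other case use \eqref{eq:shape}, \eqref{eq:K} and
\[
 \tfrac{3\sqrt3}2(1-0.258\xi)\le2.097(1.195-0.195\xi)\qquad(\xi\ge0.355).
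\]

(iii) The function $|U_T-P|$ belongs to $H^1_0(T)$, and $|T|\le3\sqrt3$. By the Faber--Krahn inequality, the first Dirichlet eigenvalue of $T$ exceeds $18/|T|>\mu$. So the coefficient of $\lambda^2$ is nonnegative.
\end{proof}

\section{The global comparison}\label{sec:global}
We now reach the average cost $\sqrt3\,a$ per triangle for every periodic point set. Nearly equilateral triangles carry $U_T$, and the others carry $P$. A penalty makes the problem convex, so that the trial field can later be chosen continuously.

Let $\T=\R^2/\Lambda$ and $c=(c_1,\ldots,c_n)\in\T^n$. The sites are the lifts of the $c_i$. Let $s(b)$ be the distance from a site $b$ to the nearest other site, except that $s(b)=0$ if $b$ carries several labels. Fix a small $\eta>0$. On the Voronoi pieces of an edge $bb'$, put
\[
 w^0=\min\{1,s(b)/\eta\}\,\min\{1,s(b')/\eta\}\,\bigl(\omega(u)g_1+\omega(v)g_2\bigr).
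\]
This field is uniformly bounded and does not depend on the choice of triangulation. Pieces between sites with a single label move continuously, and the factors vanish at collisions. Hence $w^0\in L^2(\T)$ is continuous in $c$.

Call a triangle of sites \emph{regular} if
\[
 \xi\le0.36,\qquad R\le2,\qquad h_e\ge0.58\text{ on its sides},\qquad s\ge\eta\text{ at its vertices},
\]
and the open disks having its sides as diameters contain no site. These conditions are closed in $c$. A regular triangle is acute, belongs to every Delaunay triangulation, and has $\theta'\ge0$ on each side. Using a product of cutoffs, choose $\lambda_T\in[0,1]$ continuous in $c$, equal to $0$ unless $T$ is regular, and equal to $1$ when
\begin{equation}\label{eq:one}
 \xi\le0.355,\qquad R\le1.9,\qquad \min h_e\ge0.6,\qquad \min s\ge2\eta,\qquad\min\theta'\ge\eta .
\end{equation}
Put $Y_T=P+\lambda_T(U_T-P)$ and
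\[
 \mathcal W(c)=\{w\in H^1(\T;\R^2):w=w^0\text{ on the regular triangles},\ |w|\le d+1\}.
\]
For $w\in\mathcal W(c)$, set $\Xi=x+w/\gamma$ and define
\begin{equation}\label{eq:density}
 \mathfrak e=\begin{cases}
 |\nabla Y_T|^2-\mu|Y_T|^2&\text{on a regular triangle }T,\\
 \gamma^2|\nabla\Xi|^2-\mu\gamma^2d(\Xi)^2&\text{elsewhere},
 \end{cases}
 \qquad
 J_c(w)=\int_\T\bigl(\mathfrak e+\mu|w-w^0|^2+a\bigr).
\end{equation}
The two formulas agree on a regular triangle with $\lambda_T=0$. Hence $\mathfrak e\in L^1(\T)$ and $J_c(w)$ are continuous in $(c,w)$. Also $J_c$ is convex, because $|w-w^0|^2-\gamma^2d(x+w/\gamma)^2$ is a maximum of affine functions of $w$.

\begin{proposition}\label{prop:global}
For every $c$ there is $w\in\mathcal W(c)$ with $|w|\le d+\frac12$ and
\[
 J_c(w)\le\bigl(a|H|+C\sqrt\eta\bigr)\,n,
\]
where $C$ is absolute.
\end{proposition}

We first bound the cost of a piece by a function of its angles. Let $\theta_*\in(\pi/4,\pi/2)$ satisfy $\cos2\theta_*=-\nu$, and put
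\[
 F(\theta)=\begin{cases}
 \frac23\sin\theta,&-\pi/2\le\theta\le0,\\[2pt]
 \dfrac{\sin2\theta}{1+\nu\cos2\theta},&0\le\theta\le\theta_*,\\[6pt]
 (1-\nu^2)^{-1/2},&\theta_*\le\theta\le\pi/2,
 \end{cases}
 \qquad F^*=\max\{F,1.08F\}.
\]
Since $\nu<\frac12$, the function $F$ is concave and nondecreasing on $[0,\pi/2]$. Moreover
\[
 F'(0^+)\le1.44,\qquad F(\pi/4)=1,\qquad F'(\pi/4)=2\nu,\qquad1.085\le F(\theta_*)\le1.102 .
\]

\begin{lemma}\label{lem:piece}
For a skew piece, and for a right piece with $\theta_1=0$ and $\theta_2=\theta(T,e)$,
\[
 2\E(P;\Pi)\le K\bigl(F(\theta_2)+F(-\theta_1)\bigr),\qquad
 2\E(P;\Pi)+2\mu\int_\Pi|\bar w|^2\le K\bigl(F^*(\theta_2)+F(-\theta_1)\bigr).
\]
\end{lemma}
\begin{proof}
Let $k=m_2/m_0\in[0.408,0.439]$ and $t_2=t+L$. Then $F(\theta_2)=(1+k)t_2/(1+kt_2^2)$ if $kt_2^2\le1$, and $F(\theta_2)=(1+k)/(2\sqrt k)$ otherwise. Since
\begin{equation}\label{eq:hstar}
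 G\le2\mu h_*^2\cdot0.954\,m_0,
\end{equation}
we may drop both $t^2$ terms in \eqref{eq:piececost}. Maximizing over $h$ and using $m_1\ge1.3m_2$ gives
\[
 2\E(P;\Pi)\le K(1+k)\Psi(t,L),\qquad\Psi(t,L)=\frac L{1+2.6ktL+kL^2}.
\]
If $kt_2^2\le1$, replace $2.6$ by $2$ and use $kL\le\frac12\sqrt k\,(1+kt_2L)$:
\[
 \frac{t_2}{1+kt_2^2}-\Psi\ge\frac{t}{1+kt_2^2}\cdot\frac{1+kt_2L}{1+kt_2L+ktL}
 \ge\frac t{2+\sqrt k\,t}\ge\frac{\sin\theta_1}{\sqrt{4+k}} .
\]
Otherwise
\[
 \frac1{2\sqrt k}-\Psi\ge\frac1{2\sqrt k}-\frac1{2\sqrt k+2.6kt}\ge\frac{1.3\sin\theta_1}{\sqrt{4+6.76k}} .
\]
After multiplication by $1+k$, both bounds are at least $\frac23\sin\theta_1$. This proves the first inequality.

The penalty replaces $m_j$ by $m_j-n_j$ in \eqref{eq:piececost}. These numbers are at least $0.954m_0$, $0.903m_1$ and $0.903m_2$, so \eqref{eq:hstar} still applies. With $\varsigma=(0.903/0.954)^{1/2}$, the bound becomes $K(1+k)\Psi(\varsigma t,\varsigma L)/(0.954\varsigma)$. By the first part this is at most
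\[
 \frac K{0.954\varsigma}\Bigl(F(\theta_2)-\tfrac23\varsigma\sin\theta_1\Bigr)\le K\Bigl(1.08F(\theta_2)-\tfrac23\sin\theta_1\Bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:angles}
Let $\theta_1+\theta_2+\theta_3=\pi/2$ and $|\theta_j|<\pi/2$. Put $A=\pi/2-\theta_1$ and $\Sigma=\sum_jF(\theta_j)$.

\textup{(i)} If all $\theta_j\ge0$, then $\Sigma\le2.175$ and $F(\theta_2)+F(\theta_3)\le1.44A$. Moreover,
\[
 A\le0.84\ \Longrightarrow\ \Sigma\le1.67+0.6A,\qquad\quad
 \min_j\sin\theta_j\le0.17\ \Longrightarrow\ \Sigma\le2.097 .
\]

\textup{(ii)} If some $\theta_j\le0$, then $\Sigma\le2.013$. Moreover,
\[
 A\le0.6\ \Longrightarrow\ F(\theta_2)+F(\theta_3)\le0.578+0.54A\ \text{ and }\ \Sigma\le1.68+0.54A .
\]
\end{lemma}
\begin{proof}
(i) Concavity gives $\Sigma\le3F(\pi/6)\le2.175$. The tangents at $0$ and $\pi/4$ give the next two bounds. Finally, $F(\theta)+2F(\pi/4-\theta/2)$ increases on $[0,\pi/6]$, and at $\sin\theta=0.17$ it is at most $0.246+1.849$.

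(ii) Let $-\theta$ be the nonpositive angle and $y=\sin\theta$. Then $\Sigma\le2F(\pi/4+\theta/2)-\frac23y$, which decreases for $y\ge\nu$. For $y\le\nu$,
\[
 2F(\pi/4+\theta/2)-2=\frac{2\cos\theta}{1-\nu y}-2\le\frac{0.84y-y^2}{1-0.42y}\le\frac23y+0.013,
\]
because $0.013-0.179y+0.72y^2>0$.

If $A\le0.6$, the other two angles are $-\theta$ and $A+\theta$. We have
\[
 F(A+\theta)\le\min\{1.102,\ 1+2\nu(A+\theta-\pi/4)\}.
\]
The second entry is the smaller one when $A+\theta\le0.906$, and its slope exceeds $\frac23$. Hence $F(\theta_2)+F(\theta_3)\le1.102-\frac23\sin(0.906-A)$. This is convex in $A$, and it is at most $0.578+0.54A$ at $A=0$ and $A=0.6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
\emph{The trial field.} Put $w=0$ on $Z$, and on the pieces put
\[
 w=\min\Bigl\{1,\frac{0.68\dist(x,Z)}{|\bar w|\sin\beta}\Bigr\}\,\bar w .
\]
This field is Lipschitz, and $|w|\le0.68(d+h_*)\le d+\frac12$. It differs from $\bar w$ only on the set $B$ of Lemma~\ref{lem:caps}, so $w\in\mathcal W(c)$. The map $\Xi$ sends each piece into itself. We first estimate $J_c(w)$ as if all $\lambda_T$ were zero.

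\emph{The small triangles.} We have $\int_\T\operatorname{div}w=0$, and $\int_\Pi\operatorname{div}\bar w=0$ on each piece. So the cross term in $|\gamma I+\nabla w|^2$ can be ignored, both for $w$ and for $\bar w$. On $B$,
\[
 |\nabla w|^2\le|\nabla\bar w|^2+(0.68/\sin\beta)^2\le|\nabla\bar w|^2+2.59 .
\]

Outside $B$ we have $\gamma d(\Xi)=|P|$ on a piece that is not exposed. On an exposed piece, \eqref{eq:exposed} gives $\gamma d(\Xi)\ge f(v)|g_1+g_2|$. On $B$, the squares of these lower bounds decrease by at most $(2\gamma\cdot0.68+0.68^2)r^2$.

On a piece that is not exposed, $|w-w^0|\le|\bar w|\le0.68r$. If $s\ge\eta$ at both ends of its edge, then $w=w^0$ there outside $B$. On an exposed piece we use $|w-w^0|^2\le2|\bar w|^2+2|w^0|^2$.

Altogether, the truncation adds at most $2.59+7.11r^2$ to the integrand on $B$. The three caps of a small triangle have total area at most $2h_*^2\tan\beta$. On a cap, the mean squared distance to the nearer base endpoint is at most $\frac12h_*^2(1+\frac13\tan^2\beta)$. By Lemma~\ref{lem:caps}, the truncation therefore costs at most $0.937\le0.54K$ per small triangle.

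On each Voronoi piece, $\int|w^0|^2\le\max\{4n_0,8n_1,12n_2\}\int d^2\le0.168\int d^2$. The exposed pieces together with $Z$ form a union of Voronoi pieces, so on this union we may replace $2|w^0|^2$ by $0.336d^2$. On $Z$ that term is absorbed by $-\gamma^2d^2$. A small triangle has area at most $h_*^2$, so it contributes at most $(2\gamma^2+a)h_*^2\le0.73K$.

On an exposed piece the mean of $r^2$ is $2h^2(\frac14+\frac1{12}L^2)$. The remaining mass per unit area is thus at least
\[
 2h^2\bigl[(m_2-2n_0-0.084)+(m_2-2n_2-0.028)L^2\bigr]\ge0.178h^2L^2 .
\]
Since $h\le h_*$, an exposed pair contributes at most
\begin{equation}\label{eq:expcost}
 h^2L(M-0.178\mu h^2L^2)\le K\min\{1.562,\ 0.733L\}.
\end{equation}
For $kL^2\le1$ we have $F(\theta)\ge0.704L$, where $L=\tan\theta$. So \eqref{eq:expcost} exceeds $KF(\theta)$ by at most $0.05K$ if $kL^2\le1$, and always by at most $0.48K$. We charge this \emph{excess} to the small triangle across the edge. Each small triangle is charged for at most one pair.

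\emph{Loads.} Call a site \emph{crowded} if $s<2\eta$. The \emph{load} of a small triangle is the sum of its own contribution, its caps and its excess, divided by $K$. The load of any other triangle is $\sum_eF(\theta(T,e))$, with $F^*$ in place of $F$ if it has a crowded vertex. By Lemma~\ref{lem:piece}, $J_c(w)/K$ is at most the total load.

For a right pair, we may replace its term in the load by its actual contribution. By \eqref{eq:piececost} and \eqref{eq:expcost}, that contribution is at most $Ch_e$, uniformly in $L$. We now move load between triangles by two rules.
\begin{itemize}
\item[(a)] If all angles of $T$ exceed $0.7$ and $\theta'(T,e)\le\eta$, then $T$ passes $0.078$ to its neighbor across $e$.
\item[(b)] A crowded site takes $0.3A$ from each incident triangle, where $A$ is the angle there. If it carries a single label, it passes $0.3\pi$ to each of the two triangles on the edge to a nearest site.
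\end{itemize}
A site with several labels retains $0.6\pi$. This is harmless, since it also lowers the number of triangles by at least two. It remains to show that every triangle ends with load at most $\sqrt3\,a/K+O(\sqrt\eta)$. By \eqref{eq:K}, the bound $2.097$ suffices. We omit errors $O(\sqrt\eta)$ below.

A triangle receives under (a) at most twice. If it receives twice, two of its angles $\theta$ lie in $[-\eta,\eta]$. Unless it is small, its initial load is then at most $1.2$.

\emph{Case 1: $T$ is small, with no side shorter than $2\eta$.} If $T$ receives under (a) across its long side, the exposed pair has $L\le\cot0.7<1.19$, and the excess is at most $0.05K$. So the excess and the receipts under (a) total at most $0.56$. The final load is at most $0.73+0.54+0.56$.

\emph{Case 2: $T$ has a side shorter than $2\eta$.} Suppose first that $\operatorname{diam}T<\sqrt\eta$. All contributions charged to $T$ are then $O(\sqrt\eta)$. Rule (b) adds at most $0.6\pi$, since three crowded vertices remove $0.3\pi$. The total is at most $0.156+0.6\pi<2.05$.

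Otherwise there is one short side. Its endpoints are crowded, and the opposite angle is $O(\sqrt\eta)$. So rule (b) adds at most $0.3\pi$. If $T$ is small, its area is $O(\eta)$, and the total is at most $0.54+0.56+0.3\pi<2.05$. If not, the short side contributes $O(\eta)$, and Lemma~\ref{lem:angles} bounds the total by $0.578+0.08\cdot1.102+0.156+0.3\pi<1.8$.

In the remaining cases $T$ is not small and has no side shorter than $2\eta$. By the remark above, we may assume that it receives under (a) at most once.

\emph{Case 3: $T$ has a crowded vertex, with angle $A$.} We need load at most $2.097+0.3A$ before rule (b). If all $\theta(T,e)>\eta$, nothing is received, and Lemma~\ref{lem:angles}(i) gives
\[
 1.08\Sigma\le\begin{cases}1.8036+0.648A,&A\le0.84,\\2.349,&A\ge0.84.\end{cases}
\]
Otherwise $F^*$ adds at most $0.08\cdot2\cdot1.102\le0.177$, and Lemma~\ref{lem:angles}(ii) gives
\[
 \Sigma+0.177+0.078\le\begin{cases}1.935+0.54A,&A\le0.6,\\2.268,&A\ge0.6.\end{cases}
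\]
Each of the four bounds is at most $2.097+0.3A$.

\emph{Case 4: $T$ has no crowded vertex, and \eqref{eq:one} fails.} If some $\theta(T,e)\le\eta$, the load is at most $2.013+0.078$. So let all $\theta(T,e)>\eta$; then $T$ is acute and receives nothing.

Lemma~\ref{lem:angles}(i) applies if some angle is at most $0.7$ or has cosine at most $0.17$. Assume that neither occurs. If some $\theta'(T,e)\le\eta$, rule (a) leaves at most $2.175-0.078=2.097$. Otherwise $T$ is the union of its six right pieces, none of them exposed, and its load may be replaced by $\E(P;T)/K$. Proposition~\ref{prop:local}(ii) applies if $\xi>0.355$ or $R>1.9$.

The last possibility is that the shortest side has $h<0.6$. On that side $\theta\ge\pi/6$ and $L^2\le1.41$. By \eqref{eq:piececost}, its pair costs
\[
 KF(\theta)(2y-y^2),\qquad y=4\mu h^2(m_0+m_2L^2)/M<0.55 .
\]
This lowers the load by at least $0.2F(\pi/6)>0.078$.

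\emph{The regular triangles.} Finally, restore the true values of $\lambda_T$. A regular triangle receives nothing under either rule. If \eqref{eq:one} holds, then $Y_T=U_T$, and Proposition~\ref{prop:local}(i) applies. Otherwise Cases 3 and 4 give the required bound for $P$. Proposition~\ref{prop:local}(i) gives it for $U_T$, and part (iii) then gives it for $Y_T$. Summing over the triangles proves the proposition, since $2\sqrt3=|H|$.
\end{proof}

\section{Simultaneous centering}\label{sec:centering}
We attach one site to each cell and move the sites until every trial function has mean zero. This is Weinberger's centering argument \cite{Weinberger}, applied to all cells at once.

For a nonzero, bounded, compactly supported weight $\varphi\ge0$, define $\mu_1(\varphi)$ as in \eqref{eq:mu}, using the measure $\varphi\dd x$.

\begin{proposition}\label{prop:weights}
Let $S\subset\T$ be a measurable set lying within distance $2$ of a set of $N'$ points. Let $\varphi_1,\ldots,\varphi_N$ be weights whose $\Lambda$-translates sum to $1-\1_S$. If $\mu_1(\varphi_i)\ge\mu$ for all $i$, then
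\[
 \covol\Lambda\le(N+N')|H|+C|S|,
\]
where $C$ is absolute.
\end{proposition}
\begin{proof}
Use $n=N+N'$ labels, of which the last $N'$ are fixed at the given points. Let $\varepsilon>0$, and choose $\eta$ so that the error in Proposition~\ref{prop:global} is at most $\varepsilon$.

\emph{A continuous displacement.} The sets
\[
 \mathcal K(c)=\{w\in\mathcal W(c):J_c(w)\le a|H|n+2\varepsilon\}\subset H^1(\T;\R^2)
\]
are nonempty, closed and convex. We check that they are lower semicontinuous in $c$. Let $w\in\mathcal K(c)$. After mixing in a small multiple of the field of Proposition~\ref{prop:global}, we may assume that both $|w|\le d+1$ and the bound on $J_c$ hold with room to spare.

For $c'$ near $c$, each regular triangle of $c'$ is a perturbation of a regular triangle of $c$. Choose a piecewise affine homeomorphism $\Theta$, commuting with $\Lambda$, that maps the pieces of the regular triangles of $c$ affinely onto the perturbed pieces. We can arrange that $\Theta\to\mathrm{id}$ in the Lipschitz norm as $c'\to c$. The displacement of $\Theta\circ\Xi\circ\Theta^{-1}$ then lies in $\mathcal W(c')$ and tends to $w$ in $H^1$. So it eventually lies in $\mathcal K(c')$.

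Michael's theorem \cite{Michael} states that a lower semicontinuous map from a metric space to the nonempty closed convex subsets of a Banach space has a continuous selection. Fix such a selection $w(c)$. It is bounded in $H^1\cap L^\infty$, since $c$ ranges over a torus.

\emph{A common modulus.} Put $\rho=|Y_T|$ on the regular triangles and $\rho=\gamma d(\Xi)$ elsewhere. Equivalently,
\[
 \rho=\gamma d(\Xi)+\sum_{T\text{ regular}}(|Y_T|-|P|)\1_T .
\]
So $\rho\in H^1(\T)$ depends continuously on $c$, and
\begin{equation}\label{eq:rho}
 \rho\le Cd(\Xi),\qquad\rho\le C(d+1),\qquad|\nabla\rho|^2-\mu\rho^2\le\mathfrak e .
\end{equation}
Now regard $c_1,\ldots,c_N$ as points of $\R^2=\mathbb C$, and put
\[
 V_i=\rho\,\frac{\Xi-c_i}{|\Xi-c_i|},
\]
with $V_i=0$ where $\rho=0$. On the cone $\rho\le C|z|$, the map $(\rho,z)\mapsto\rho z/|z|$ is Lipschitz, and it is smooth away from the vertex. Thus $V_i\in H^1_{\rm loc}$ is continuous in $c$.

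\emph{The phases.} We claim that for each $c$ and $i$ there is a smooth real function $\chi$ with
\begin{equation}\label{eq:phase}
 \int\varphi_i\bigl(|\nabla(e^{\mathrm i\chi}V_i)|^2-\mu\rho^2\bigr)<\int\varphi_i\,\mathfrak e+\varepsilon .
\end{equation}
Apply Lemma~\ref{lem:phase} with $b=c_i$. Off the regular triangles take $\chi=\chi_b\circ\Xi$. Then $e^{\mathrm i\chi}V_i=\gamma(d\,e^{\mathrm i\psi_b})\circ\Xi$, whose gradient has norm at most $\gamma|\nabla\Xi|$.

On a right piece of a regular triangle, use the coordinates \eqref{eq:piece}. Let $\Pi_*(x)$ be the point of the base at polar angle $\min\{|\arg Y_T(x)|,\theta(T,e)\}$ about the apex. Using one branch of $\psi_b$ on the piece, take
\[
 \chi=\chi_b\circ\Xi+\psi_b\circ\Pi_*-\psi_b\circ\Xi .
\]
These definitions match across the circumradii and the bases. They also match on $\partial T$, where $Y_T=P$. Now $e^{\mathrm i\chi}V_i=|Y_T|e^{\mathrm i\psi_b\circ\Pi_*}$ and $|\nabla(\psi_b\circ\Pi_*)|\le|\nabla\arg Y_T|$. In both regions, therefore,
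\[
 |\nabla(e^{\mathrm i\chi}V_i)|^2-\mu\rho^2\le\mathfrak e\quad\text{a.e. in }\R^2 .
\]

The function $\chi$ is locally bounded, and $\chi\min\{1,(\rho/\delta-1)_+\}$ belongs to $H^1_{\rm loc}$ for $\delta>0$. This cutoff changes the energy density only on $\{0<\rho<2\delta\}$, and there by at most $C(1+|\nabla\Xi|^2)$. Taking $\delta$ small and mollifying proves \eqref{eq:phase}.

\emph{The fixed point.} We have $|\nabla V_i|^2\le|\nabla\rho|^2+\rho^2|\nabla\Xi|^2/|\Xi-c_i|^2$. By \eqref{eq:rho}, there is $\ell$ such that $\chi=0$ satisfies \eqref{eq:phase} whenever $|c_i|\ge\ell-1$. We may also assume that $|\Xi|\le\ell$ on the supports of the weights, for all $c$.

Inequality \eqref{eq:phase} is open in $c$ and convex in $\chi$. A partition of unity on the product of the disks $|c_i|\le\ell$ therefore gives phases $\chi_i(c)$ that satisfy \eqref{eq:phase}, are continuous in $c$, and vanish when $|c_i|=\ell$. The means
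\[
 \mathfrak m_i(c)=\int\varphi_i\,e^{\mathrm i\chi_i(c)}V_i
\]
are continuous, and $\mathfrak m_i\cdot c_i\le0$ when $|c_i|=\ell$. Apply Brouwer's theorem to $c\mapsto c+\mathfrak m(c)$ followed by the projection onto the product of disks. At a fixed point all the means vanish.

At that point the left side of \eqref{eq:phase} is nonnegative, because $\mu_1(\varphi_i)\ge\mu$. Summing over $i$ and using \eqref{eq:rho}, with $d\le2$ on $S$, gives
\[
 0\le\int_{\T\setminus S}\mathfrak e+N\varepsilon
 \le J_c(w)-a\covol\Lambda+\mu\int_S\rho^2+N\varepsilon
 \le a(n|H|-\covol\Lambda)+C|S|+(N+2)\varepsilon .
\]
Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:region}]
In Theorem~\ref{thm:main} we may assume that the minimum is positive. Rescale it to $\mu$ and apply Proposition~\ref{prop:weights} with $S=\varnothing$.

For Theorem~\ref{thm:region}, let $\Lambda$ be a large multiple of the honeycomb lattice. Add as cells the hexagons of $\T$ that meet $\Omega$ in a null set. The uncovered set $S$ lies in $N_\partial(\Omega)$ hexagons, whose centers serve as the $N'$ fixed points. Apply Proposition~\ref{prop:weights} and subtract the area of the added hexagons.
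\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) We may rescale so that $\mu_1(\Omega)=\mu$. The tiles meeting a disk of radius $R$ number $N\asymp R^2$, and their union has $N_\partial=O(R)$. Theorem~\ref{thm:region} gives $|\Omega|\le|H|$ as $R\to\infty$.

(ii) If $\min_i\mu_1(\Omega_i)=t^2\mu$, Theorem~\ref{thm:region} applied to $t\Omega$ gives $t^2|\Omega|\le N|H|+O(1+t)$. This is the upper bound.

Conversely, tile the plane by regular hexagons of area $|\Omega|N^{-1}(1+C'N^{-1/2})$, with $C'$ large, and keep those inside $\Omega$. Cut the remainder into convex sets of diameter at most the inradius of these hexagons. This needs only $O(\sqrt N)$ sets, so we can arrange for exactly $N$ cells in total. The inequality $\mu_1\ge\pi^2/\operatorname{diam}^2$ for convex sets \cite{PW} shows that the hexagons attain the minimum.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{equation}{0}
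\renewcommand{\theequation}{A.\arabic{equation}}
Numerical Lemma~\ref{num:mu} follows from Barta's method of positive solutions. Numerical Lemma~\ref{num:profile} follows from separation of variables on a rectangle inscribed in $H$.

\begin{proof}[Proof of Numerical Lemma~\ref{num:mu}]
Let $\mu_0=3.01$. Define $\alpha,\kappa,\tau>0$ by $3\alpha^2=\mu_0-\pi^2/4$, $3\kappa^2=\mu_0$ and $3\tau^2=\pi^2-\mu_0$. Put
\[
 X=\sin\frac{\pi u}2\cos\alpha v,\qquad Y=\bigl(45+\phi(v)\cos\pi u\bigr)\sin\kappa v,\qquad
 \phi(v)=\frac{\kappa\sinh\tau v}{\tau\sin\kappa v}.
\]
On $[0,1]$, Taylor expansion gives $0\le\phi'/\phi\le1.1v$ and $1+v^2/2\le\phi\le e^{0.55}<1.734$. Both $X$ and $Y$ are positive in $\Delta$ and solve $-(\partial_u^2+3\partial_v^2)W=\mu_0W$. Their $u$-derivatives vanish on $u=1$, and $X_v=Y=0$ on $v=0$. Expanding the weighted energies of $p/X$ and $q/Y$ gives
\[
 (\mu-\mu_0)\int_\Delta(p^2+q^2/3)\dd u\dd v\ge\frac13\int_0^1S(u)\,p(u,u)^2\dd u,
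\]
where
\[
\begin{gathered}
 S=S_0+\frac{3(\phi'/\phi)\cos\pi u+\pi\sin\pi u}{E},\qquad E=\frac{45}\phi+\cos\pi u,\\
 S_0=3\kappa\cot\kappa u-\frac{3\pi}2\cot\frac{\pi u}2-9\alpha\tan\alpha u .
\end{gathered}
\]
We show that $S\ge0$. We have $24.9\le E\le46$, and $E\le40$ for $u\ge\frac12$. The coefficient of $u^{2j-1}$ in $S_0$ is a positive multiple of $(\pi/2)^{2j}-\kappa^{2j}-3(4^j-1)\alpha^{2j}$, which is positive for $j\ge2$. The first four terms give
\[
 S_0\ge Q(u):=-0.164u+0.24u^3+0.081u^5+0.022u^7 .
\]
For $u\le\frac12$,
\[
 ES\ge46(-0.164u+0.24u^3)+\pi^2u-\pi^4u^3/6\ge0 .
\]

For $u\ge\frac12$ we have $ES\ge EQ+g$, where $g=\pi\sin\pi u+3.3u\cos\pi u$. Both $Q''$ and $g''$ increase on $[\frac12,1]$, and
\[
\begin{gathered}
 Q(\tfrac34)>0,\quad0.396<Q'(\tfrac34)<0.4,\quad Q''(\tfrac12)>0.94,\quad Q''(\tfrac34)>1.98,\\
 g(\tfrac12)=\pi,\quad g(\tfrac34)>0.47,\quad g'(\tfrac34)>-14.82,\quad-19.4<g''(\tfrac34)<0 .
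\end{gathered}
\]
Let $0\le t\le\frac14$. Taylor's formula, together with the concavity of $g$ on $[\frac12,\frac34]$, gives
\[
 ES\ge\begin{cases}0.47-5t+14.9t^2,&u=\frac34+t,\\0.47-5.4t+18.8t^2,&u=\frac34-t.\end{cases}
\]
Both quadratics have negative discriminant.
\end{proof}

\begin{proof}[Proof of Numerical Lemma~\ref{num:profile}]
\emph{The expansion.} The function $U_1$ is odd in $x_1$ and even in $x_2$, and it satisfies the Neumann condition on $x_1=\pm1$. Put $k_j=(2j+1)\pi/2$, $s_j(u)=\sin k_ju$ and $\beta_j=|k_j^2-\mu|^{1/2}$. On the rectangle $|x_1|<1$, $|x_2|<1/\sqrt3$, which contains $\Delta$,
\[
 U_1=\alpha_0s_0(x_1)\cos\beta_0x_2+\sum_{j\ge1}\alpha_js_j(x_1)\cosh\beta_jx_2,\qquad f=\sum_{j\ge0}\alpha_js_j .
\]
The Hessian identity of Section~\ref{sec:spectrum} gives
\[
 \int_H\bigl[(\partial_{11}U_1-\partial_{22}U_1)^2+4(\partial_{12}U_1)^2\bigr]=\mu^2\int_HU_1^2=\sqrt3\,a\mu .
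\]
On the rectangle the modes are orthogonal for this form. Mode $0$ contributes at least $\frac2{\sqrt3}(k_0^2-\beta_0^2)^2\alpha_0^2\ge3.98\alpha_0^2$. Mode $j\ge1$ contributes at least $w_j\alpha_j^2$, where
\[
 w_j=4k_j^2\beta_j\sinh\frac{2\beta_j}{\sqrt3},\qquad w_1\ge30300,\qquad w_j\ge30300\cdot200\cdot37^{j-2}\quad(j\ge2).
\]
The last bound uses $\beta_{j+1}-\beta_j\ge\pi$. Define $\alpha\ge0$ by $\sum_{j\ge1}w_j\alpha_j^2=30300\alpha^2$. Then
\begin{equation}\label{eq:H2}
 30300\alpha^2+3.98\alpha_0^2\le\sqrt3\,a\mu .
\end{equation}

\emph{The norm.} Let $I=\int_\Delta p\,s_0(u)\dd u\dd v=\sum_j\alpha_jI_j$. By \eqref{eq:angle} and \eqref{eq:kappa},
\begin{equation}\label{eq:aI}
 a=\frac{2\mu I^2}{(1-\varkappa)^2\bigl(\frac13+\frac2{3\pi^2}\bigr)\cos^2\vartheta}\in[18.95I^2,\ 20.13I^2].
\end{equation}
Put $b_j=\beta_j/\sqrt3$. We have $I_0=\int_0^1s_0^2\,b_0^{-1}\sin b_0u\dd u$ with $0.1808\le b_0^2\le0.2034$. Since $\int_0^1us_0^2=0.35132\ldots$ and $\int_0^1u^3s_0^2=0.21538\ldots$, this gives $0.344\le I_0\le0.345$. For $j\ge1$,
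\[
 I_j=\int_0^1\cosh b_jv\,\Bigl(\frac{\sin(j+1)\pi v}{2(j+1)\pi}-\frac{\sin j\pi v}{2j\pi}\Bigr)\dd v .
\]
Hence
\[
\begin{gathered}
 |I_1|=\frac{\cosh b_1+1}{2(b_1^2+\pi^2)}+\frac{\cosh b_1-1}{2(b_1^2+4\pi^2)}\le0.283,\\
 \sum_{j\ge2}\frac{I_j^2}{w_j}\le\sum_{j\ge2}\frac3{8\pi^2j^2k_j^2\beta_j^3}\le4\cdot10^{-7}.
\end{gathered}
\]
By Cauchy--Schwarz, $|I-\alpha_0I_0|\le0.31\alpha$. Now \eqref{eq:H2} and \eqref{eq:aI} give
\[
 30300\alpha^2+3.98\alpha_0^2\le107.4\,(0.345|\alpha_0|+0.31\alpha)^2 .
\]
Thus $\alpha_0\ne0$. Normalize $\alpha_0=1$. Then $\alpha\le0.0175$, and \eqref{eq:aI} gives $2.17\le a\le2.48$.

\emph{The profile.} Parseval's identity gives
\[
 \frac{\pi^2}4\le D\le\frac{\pi^2}4(1+9\alpha^2),\qquad\frac12\le m_0+m_2\le\frac{1+\alpha^2}2 .
\]
For any numbers $y_j$, Cauchy--Schwarz gives $\sum_{j\ge1}|y_j\alpha_j|\le C_y\alpha$, where
\[
 C_y^2=y_1^2+\sum_{j\ge2}\frac{y_j^2}{200\cdot37^{j-2}} .
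\]
We use the following values:
\[
\begin{array}{c|cccccc}
 y_j&1&(2j+1)^2&k_j+1&1/k_j&2/(\pi j)^2&(5/6-2/k_j^2)^{1/2}\\\hline
 C_y\le&1.003&9.2&5.76&0.213&0.2027&0.865
\end{array}
\]
The first column bounds $|\gamma-1|$, and hence $G$. Since $|s_j'|\le(2j+1)^2s_0'$, the second gives $f'\ge0.83s_0'$. Since $\omega=\sum_j\alpha_j(s_j-(-1)^ju)$, the third gives $|\omega|\le(\pi/2-1+0.101)u$. The fourth gives $\int_0^1f\ge0.6328$, so $m_1\ge0.2$.

Next, $|\int_0^1(2u-1)s_0s_j|\le2/(\pi j)^2$ for $j\ge1$. The fifth column therefore gives
\[
 |m_0-m_2-2/\pi^2|\le0.4054\alpha+\alpha^2/2\le0.00725,
\]
which yields the bounds on $m_0$, $m_2$ and $\nu$.

Finally, $\|s_j-(-1)^ju\|_2^2=5/6-2/k_j^2$. So the last column gives $\|\omega-\omega_0\|_2\le0.0152$, where $\omega_0=s_0-u$. We have
\[
\begin{gathered}
 \int_0^1u\omega_0^2=\frac12-\frac{15}{\pi^2}+\frac{32}{\pi^3}<0.1107^2,\qquad
 \int_0^1\omega_0=\frac2\pi-\frac12,\\
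 \int_0^1(1-u)\omega_0^2=\frac13+\frac7{\pi^2}-\frac{32}{\pi^3}<0.1027^2 .
\end{gathered}
\]
The triangle inequality now gives the bounds on $n_0$, $n_1$ and $n_2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BF} D. Bucur and I. Fragal\`a, \emph{Proof of the honeycomb asymptotics for optimal Cheeger clusters}, Adv. Math. \textbf{350} (2019), 97--129.
\bibitem{BFVV} D. Bucur, I. Fragal\`a, B. Velichkov and G. Verzini, \emph{On the honeycomb conjecture for a class of minimal convex partitions}, Trans. Amer. Math. Soc. \textbf{370} (2018), 7149--7179.
\bibitem{CL} L. A. Caffarelli and F. H. Lin, \emph{An optimal partition problem for eigenvalues}, J. Sci. Comput. \textbf{31} (2007), 5--18.
\bibitem{CFN} A. Cesaroni, I. Fragal\`a and M. Novaga, \emph{A note on the honeycomb optimality among periodic convex tilings}, arXiv:2507.01566.
\bibitem{DengLuo} K. Deng and S. Luo, \emph{The BCC lattice maximizes the first positive Neumann eigenvalue among 3D lattice Voronoi cells}, arXiv:2611.18368.
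\bibitem{FT} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.
\bibitem{Grisvard} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.
\bibitem{Hales} T. C. Hales, \emph{The honeycomb conjecture}, Discrete Comput. Geom. \textbf{25} (2001), 1--22.
\bibitem{LS} R. S. Laugesen and B. A. Siudeja, \emph{Maximizing Neumann fundamental tones of triangles}, J. Math. Phys. \textbf{50} (2009), 112903.
\bibitem{Li} Y. Li, \emph{A proof of the polygonal Faber--Krahn inequality}, arXiv:2611.27968.
\bibitem{LuoXie} S. Luo and B. Xie, \emph{The regular $N$-gon maximizes first positive Neumann eigenvalue among simple polygons with at most $N$ sides and fixed area}, arXiv:2611.26729.
\bibitem{Michael} E. Michael, \emph{Continuous selections. I}, Ann. of Math. \textbf{63} (1956), 361--382.
\bibitem{PW} L. E. Payne and H. F. Weinberger, \emph{An optimal Poincar\'e inequality for convex domains}, Arch. Rational Mech. Anal. \textbf{5} (1960), 286--292.
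\bibitem{Polya} G. P\'olya, \emph{On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. (3) \textbf{11} (1961), 419--433.
\bibitem{Rivin} I. Rivin, \emph{A characterization of ideal polyhedra in hyperbolic $3$-space}, Ann. of Math. \textbf{143} (1996), 51--70.
\bibitem{Szego} G. Szeg\H{o}, \emph{Inequalities for certain eigenvalues of a membrane of given area}, J. Rational Mech. Anal. \textbf{3} (1954), 343--356.
\bibitem{Weinberger} H. F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. \textbf{5} (1956), 633--636.
\end{thebibliography}
\end{document}
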